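\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Bz}{\mathbf{B}^0}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Rationality of four-dimensional klt singularities]{On the rationality of four-dimensional Kawamata log terminal singularities in mixed and positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

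\begin{document}

\begin{abstract}
We prove that an excellent four-dimensional Kawamata log terminal singularity, of mixed or of equal characteristic, is rational and Cohen--Macaulay once its residue field is perfect of characteristic larger than an absolute constant. We assume that it has a log resolution with an ample exceptional divisor. When the boundary can be enlarged to create a minimal log canonical centre of dimension one or two, residue characteristic $p>5$ suffices, and this bound is sharp.
\end{abstract}

\maketitle

\section{Introduction}

Kawamata log terminal (klt) singularities are the singularities with which the Minimal Model Program (MMP) works. In characteristic zero they are rational, hence Cohen--Macaulay \cite[Theorem 5.22]{KM}. The proof rests on Kawamata--Viehweg vanishing, and in residue characteristic $p>0$ the statement can fail. There are three-dimensional counterexamples for $p=2,3,5$ (\cite{CT}, \cite{Ber}, \cite{ABL}), and counterexamples for every $p$ whose dimension grows with $p$ (\cite[Remark 5.3]{HW19}, \cite{Tot}).

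Hacon and Witaszek \cite{HW19} proved that klt threefolds over an algebraically closed field of large characteristic have rational singularities. Arvidsson, Bernasconi and Lacini \cite{ABL} found the optimal bound $p>5$. Bernasconi and Koll\'ar \cite{BK} extended the theorem to excellent threefolds with perfect residue fields, and so to mixed characteristic; see \cite{Bhu} for imperfect fields. In dimension four, $\Q$-factorial klt singularities of characteristic $p>5$ with a log resolution are Witt-rational \cite{HW23}. This weaker property does not control depth.

Here we prove the full statement in dimension four, for excellent schemes. We call a log resolution \emph{good} if it is projective and its exceptional locus supports a relatively ample divisor.

\begin{theorem}\label{thm:main}
There is a natural number $p_0$ with the following property. Let $(X,\Delta)$ be a four-dimensional klt pair, where $X$ is an excellent scheme with a dualizing complex whose closed points have perfect residue fields of characteristic greater than $p_0$. Let $\pi\colon V\to X$ be a good log resolution of $(X,\Delta)$. Then $X$ has rational singularities: it is Cohen--Macaulay, $R\pi_*\cO_V=\cO_X$, and $R\pi_*\omega_V=\omega_X$. Moreover, $\cO_X(D)$ is Cohen--Macaulay for every $\Q$-Cartier Weil divisor $D$.
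\end{theorem}

The scheme $X$ need not be $\Q$-Gorenstein, and the coefficients of $\Delta$ are arbitrary. The constant is that of the following recent theorem of Jiang, who credits J.~Liu with the boundedness results behind it.

\begin{theorem}[{\cite[Theorem 1.3]{Jia}}]\label{thm:jiang}
There is an integer $p_0\geq 5$ such that the following holds. Let $T$ be a projective threefold of Fano type over an algebraically closed field of characteristic $p>p_0$. If $(T,\Delta)$ is klt and $G$ is a $\Q$-Cartier Weil divisor with $G-(K_T+\Delta)$ nef and big, then $H^i(T,\cO_T(G))=0$ for $i>0$.
\end{theorem}

For a large class of singularities we can do without Theorem \ref{thm:jiang}, and we get the best possible bound (see Remark \ref{rem:sharp}).

\begin{theorem}\label{thm:five}
Let $X$ be the spectrum of a four-dimensional excellent local ring with a dualizing complex and a perfect residue field of characteristic $p>5$, and let $(X,\Delta)$ be klt. Let $\Gamma\geq0$ be a $\Q$-Cartier $\Q$-divisor such that $(X,\Delta+\Gamma)$ is log canonical and has a good log resolution $\pi$. Suppose that this pair has a log canonical centre of dimension one or two, and that the closed point is not a log canonical centre. Then the conclusions of Theorem \ref{thm:main} hold.
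\end{theorem}

We do not remove the assumption on resolution, but we use only the one given resolution. Good log resolutions exist if log resolutions exist for all birational models \cite{KW}. For varieties in large characteristic a proof of resolution is sketched in \cite{Rep}; we do not rely on it. Our arguments do not cover imperfect residue fields or dimension five.

Section 2 collects the results on threefolds and on $+$-stable sections that we use. Section 3 establishes the restriction sequence on plt fourfolds and the vanishing theorems that go with it. Section 4 constructs the necessary flips, and Section 5 uses them to construct plt blow-ups. The two theorems are proved in Section 6, and Section 7 contains applications and questions.

\subsection{Sketch of the proof}
As in \cite{HW19}, we look for a plt blow-up $Y\to X$ with exceptional divisor $S$, and filter $\cO_Y$ by the sheaves $\cO_Y(-mS)$. In dimension three, $Y$ is strongly $F$-regular along $S$. This identifies the graded pieces and shows that $Y$ itself has rational singularities. In dimension four $S$ need not be $F$-regular, however large $p$ is. We identify the graded pieces by a local cohomology argument instead (Proposition \ref{prop:ses}). We compare $Y$ with $V$ by following the cohomology of the structure sheaf through an MMP from $V$ to $Y$.

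When $X$ is a $\Q$-factorial variety over a field or a discrete valuation ring, such an MMP is provided by \cite[Theorem 1.1]{HW23}. In general we use Koll\'ar's MMP without $\Q$-factoriality \cite{Kol}. Each of its flipping contractions has an anti-ample boundary component $S$ and an ample boundary component $A$. The flips of this type in \cite[Theorem 1.5]{HW23} need relative $F$-regularity, or its analogue in mixed characteristic, which is available for standard coefficients. Our main technical result, Theorem \ref{thm:flip}, removes this requirement.

The point is to lift sections of $-lA$ from $S$. We first lift them up to a fixed error, working on a resolution of $S$. The error can then be made trivial along every curve of the log canonical model $S^+$ of $S$ that matters. Thus the obstruction to lifting is concentrated at finitely many closed points of $S^+$. It vanishes because the klt threefold $S^+$ is Cohen--Macaulay. In this way the three-dimensional theorem takes the place of $F$-regularity.

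\section{Preliminaries}

A \emph{base ring} is an excellent local domain $(R,\fm)$ with a dualizing complex and a perfect residue field of characteristic $p>5$. Unless we say otherwise, schemes are normal, integral and projective over a base ring, dimension is absolute, and positivity is relative to $R$. If a scheme is generically finite over its image in $\Spec R$, then every $\Q$-Cartier divisor on it is big. Boundaries have rational coefficients. We follow \cite{KM} and \cite{BMP} for the terminology of the MMP, and write $H^i(Y,D)$ for $H^i(Y,\cO_Y(D))$.

\subsection{Threefolds}
For three-dimensional klt pairs we use log resolutions, the cone and base point free theorems, $\Q$-factorialisations, extraction of divisors, and the MMP with scaling. We also use the Bertini theorem for log resolutions, which allows us to add a general ample $\Q$-divisor to a klt boundary. See \cite[Sections 2 and 9]{BMP} when the image in $\Spec R$ has positive dimension, and \cite{BW}, \cite{GNT} when it is a point.

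\begin{theorem}[{\cite[Theorems 3 and 19, Claim 10]{BK}}]\label{thm:BK}
Let $(T,B)$ be a three-dimensional klt pair, let $0\leq\Delta\leq B$, and let $G$ be a Weil divisor.
\begin{enumerate}
\item If $G+\Delta$ is $\Q$-Cartier, then $\cO_T(G)$ is Cohen--Macaulay.
\item If $M=G-K_T-\Delta$ is $\Q$-Cartier and $\mu\colon T'\to T$ is a log resolution of $(T,B)$, then $R\mu_*\cO_{T'}(K_{T'}+\lceil\mu^*M\rceil)=\cO_T(G)$.
\end{enumerate}
Moreover, the reduced boundary of a three-dimensional plt pair is normal.
\end{theorem}

By (2), the cohomology of $G$ depends only on the pullback of $M$ to a high birational model.

\begin{theorem}[{\cite[Theorem 1.1]{ABL}}]\label{thm:ABL}
Let $E$ be a surface of del Pezzo type over a perfect field of characteristic $p>5$. If $(E,\Delta)$ is klt and $G$ is a Weil divisor with $G-(K_E+\Delta)$ nef and big, then $H^i(E,G)=0$ for $i>0$.
\end{theorem}

\subsection{$+$-stable sections}\label{ss:B0}
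In this subsection $R$ is complete with algebraically closed residue field. For a $\Q$-Cartier $\Q$-divisor $M$ on $Y$, let
\[
\Bz(Y;M)\subseteq H^0(Y,K_Y+\lceil M\rceil)
\]
be the intersection, over all normal alterations $\rho\colon Y'\to Y$, of the images under the trace of $H^0(Y',K_{Y'}+\lceil\rho^*M\rceil)$. Finite covers give the same module \cite[Section 4]{BMP}. It is unchanged by birational pullback of $M$, it increases with $M$, and $\Bz(Y;M-\dv\sigma)=\sigma\Bz(Y;M)$ for a rational function $\sigma$. For a pair $(Y,\Delta)$ and a Cartier divisor $L$, put $\Bz(Y,\Delta;L)=\Bz(Y;L-K_Y-\Delta)$.

\begin{theorem}[{\cite[Lemma 4.26, Theorems 7.2 and 7.11]{BMP}}]\label{thm:B0}
Let $L$ be a Cartier divisor on $Y$.
\begin{enumerate}
\item Let $(Y,S+\Delta)$ be a pair, where $S\not\subseteq\Supp\Delta$ is a $\Q$-Cartier prime divisor, and suppose that $L-(K_Y+S+\Delta)$ is ample. For $0\leq b<1$, every element of $\Bz(S^\nu,\Diff(\Delta);L|_{S^\nu})$ is the restriction of an element of $\Bz(Y,bS+\Delta;L)$.
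\item Let $(Y,\Delta)$ be a pair which, at a closed point $y$, has simple normal crossings and coefficients less than one. Suppose that $L-K_Y-\Delta-(\dim Y+1)H$ is ample for some very ample $H$. Then $\Bz(Y,\Delta;L)$ generates $\cO_Y(L)$ at $y$.
\end{enumerate}
\end{theorem}

We need a variant of (1) with no assumption on $K_Y+S$. Given a prime divisor $S$, we choose $K_Y$ so that $S$ does not appear in $K_Y+S$, and we define $K_{S^\nu}$ by the residue. The residue map then becomes restriction of rational functions.

\begin{lemma}\label{lem:lift}
Let $M$ be a big and semiample $\Q$-divisor on $Y$, and let $S\not\subseteq\Supp M$ be a prime divisor. Every element of $\Bz(S^\nu;M|_{S^\nu})$ is the restriction of an element of $H^0(Y,K_Y+S+\lceil M\rceil)$.
\end{lemma}

\begin{proof}
We repeat the argument of \cite[Theorem 7.2]{BMP}. Let $d=\dim Y$, let $\overline Y$ be the absolute integral closure, and let $\overline S\subset\overline Y$ lie over $S$. The pullback of $-M$ defines a line bundle $\mathcal N$ on $\overline Y$. The sequence
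\[
0\to\cO_Y(\lfloor-M\rfloor-S)\to\cO_Y(\lfloor-M\rfloor)\to\mathcal Q\to0
\]
maps to $0\to\mathcal N(-\overline S)\to\mathcal N\to\mathcal N|_{\overline S}\to0$. Write $H^i_\fm$ for the cohomology of $R\Gamma_\fm R\Gamma$. By Bhatt's vanishing theorem (\cite{Bha}, \cite[Section 3]{BMP}), $H^{d-1}_\fm(\mathcal N)=0$. Hence the kernel of the connecting map
\[
H^{d-1}_\fm(\mathcal Q)\to H^d_\fm(\cO_Y(\lfloor-M\rfloor-S))
\]
is contained in the kernel of $H^{d-1}_\fm(\mathcal Q)\to H^{d-1}_\fm(\mathcal N|_{\overline S})$. The Matlis dual of the first map is the residue map on $H^0(Y,K_Y+S+\lceil M\rceil)$. The Matlis dual of the second has image $\Bz(S^\nu;M|_{S^\nu})$ by \cite[Section 4]{BMP}.
\end{proof}

\section{The restriction short exact sequence}

The following statement extends \cite[Proposition 3.1]{HW19}. It does not need a resolution of $Y$.

\begin{proposition}\label{prop:ses}
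Let $(Y,S+B)$ be a plt pair of dimension three or four, where $S$ is a $\Q$-Cartier prime divisor, and let $D$ be a $\Q$-Cartier Weil divisor. Then $S$ is normal, $\cO_Y(D)$ is Cohen--Macaulay along $S$, and there is an exact sequence
\[
0\to\cO_Y(D-S)\to\cO_Y(D)\to\cO_S(G_D)\to0 .
\]
Here $\cO_S(G_D)$ is Cohen--Macaulay, and $G_D\sim_\Q D|_S-\Delta_D$ with $0\leq\Delta_D\leq\Diff_S(B)$. If $S\not\subseteq\Supp D$, then $G_D=\lfloor D|_S\rfloor$ and the last map is restriction of functions.
\end{proposition}

\begin{proof}
Let $\mathcal Q_D$ be the cokernel and let $\nu\colon S^\nu\to S$ be the normalisation. By the computation on plt surfaces in \cite[Section 3]{HW19} and \cite[Lemma 5]{BK}, the sheaf $\mathcal Q_D$ is torsion free on $S$, and its $S_2$-hull is $\nu_*\cO_{S^\nu}(G_D)$ with $G_D$ as described. It equals this hull wherever $\cO_Y(D-S)$ is $S_3$. For $D=0$ this equality says that $S$ is normal. The pair $(S^\nu,\Diff(B))$ is klt, so $\cO_{S^\nu}(G_D)$ is Cohen--Macaulay, by Theorem \ref{thm:BK} if $\dim S=3$. It remains to show that all the sheaves $\cO_Y(D)$ are Cohen--Macaulay at each $y\in S$. We localise at $y$.

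Suppose that $y$ has codimension three. In residue characteristic zero, \cite[Theorem 19]{BK} applies. In residue characteristic $p$ the residue field may be imperfect, and we argue as in \cite[Proposition 2.12]{HW19}. On a small $\Q$-factorialisation, run the MMP for $K+S+(1+\epsilon)B\sim_\Q-\epsilon(K+S)$. We obtain a small morphism $Y_1\to Y$ such that $(Y_1,S_1)$ is plt and $-(K_{Y_1}+S_1)$ is semiample. The different on $S_1$ has standard coefficients and $S_1\to S$ is birational. By \cite[Theorem 7.14 and Corollary 7.5]{BMP}, $Y_1$ is globally $+$-regular, and hence so is $Y$. Therefore $\cO_Y(D)\to\rho_*\cO_{Y'}(\rho^*D)$ splits for every finite normal cover $\rho$. The divisor $D$ becomes principal on such a cover. So $H^i_y(\cO_Y(D))$ embeds in the $i$-th local cohomology of the absolute integral closure, which vanishes for $i<3$ by \cite{Bha}, \cite[Section 3]{BMP}.

Now let $y$ have codimension four, and let $U$ be the punctured spectrum. By the previous case, $\mathcal Q_D$ agrees with its hull on $U$. Hence
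\[
H^1(U,\mathcal Q_D)=H^2_y(\nu_*\cO_{S^\nu}(G_D))=0,
\]
and $H^2_y(\cO_Y(D-S))\to H^2_y(\cO_Y(D))$ is surjective for every $D$. Let $s$ be an equation of a Cartier multiple of $S$. Composing these maps, we see that $s$ acts surjectively on $H^2_y(\cO_Y(D))$. This module has finite length because $\cO_Y(D)$ is $S_2$, so it is zero.

It follows that $\mathcal Q_D$ equals its hull at $y$, and thus $H^2_y(\mathcal Q_D)=0$. So $H^3_y(\cO_Y(D-S))\to H^3_y(\cO_Y(D))$ is injective for every $D$. Then $s$ acts injectively on $H^3_y(\cO_Y(D))$, which forces this module to vanish.
\end{proof}

We next prove the vanishing theorem that will be applied to the sheaves $\cO_S(G_D)$. For varieties, a relative statement of this kind is also treated in \cite[Section 8]{Jia}. The choice of the divisor $E$ below follows \cite[Proposition 2.15]{GNT}.

\begin{proposition}\label{prop:KV}
Let $(T,B)$ be a three-dimensional klt pair with $-(K_T+B)$ nef and big. Let $0\leq\Delta\leq B$, and let $G$ be a Weil divisor such that $M=G-K_T-\Delta$ is $\Q$-Cartier, nef and big. Assume that $T$ is not mapped to the closed point of $\Spec R$, or that $p>p_0$. Then $H^i(T,G)=0$ for $i>0$.
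\end{proposition}

\begin{proof}
By Theorem \ref{thm:BK}(2) we may replace $T$ by a small $\Q$-factorialisation. If $T$ is mapped to the closed point, we extend the residue field to its algebraic closure and apply Theorem \ref{thm:jiang}. Otherwise we replace $R$ by a localisation of $H^0(T,\cO_T)$, so that $\dim R>0$ and the closed fibre is connected. Adding the same small effective divisor to $\Delta$ and to $B$, we may assume that $M$ and $L=-(K_T+B)$ are ample.

Take a log resolution $\mu\colon T'\to T$ of $(T,B)$ and of $\fm$. Write $\fm\cO_{T'}=\cO_{T'}(-F)$ and $K_{T'}+B'=\mu^*(K_T+B)$. Choose a small effective $\Q$-divisor $N$, supported on $F$ and the exceptional locus, with general coefficients, such that $\mu^*L-N$ is ample. There is $c>0$ for which $B'+N+cF$ has one component $E\subseteq\Supp F$ with coefficient one, all other coefficients being smaller. Since $-F$ is nef, we can add a general ample $\Q$-divisor $\Gamma\sim_\Q\mu^*L-N-cF$. Push the resulting boundary down to $T$, and extract $E$ if it is exceptional. We obtain a $\Q$-factorial plt pair $(T_0,E+B_0)$ with $K_{T_0}+E+B_0\sim_\Q0$. Away from $E$, the divisor $B_0$ dominates the transform of $\Delta$. We keep the letter $M$ for its pullback to $T_0$ and for the later pushforwards.

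Say that a $\Q$-divisor is \emph{big along $E$} if it is $\Q$-linearly equivalent to the sum of an ample divisor and an effective divisor not containing $E$. This property survives pushforward under birational contractions of $\Q$-factorial schemes that do not contract $E$. In particular $B_0$, which dominates the pushforward of $\Gamma$, has it. A nonzero element of $\fm$ shows that $-E$ is $\Q$-linearly equivalent to an effective divisor not containing $E$. As $M-sE$ is ample for small $s>0$, it is big along $E$ for every $s>0$.

We have $-\epsilon E\sim_\Q K_{T_0}+(1-\epsilon)E+B_0$, so we can run a $(-E)$-MMP with scaling of $M$. It does not contract $E$, and it ends with $-E$ nef. Thus we get $\Q$-factorial plt pairs $(T_j,E+B_j)$, for $0\leq j\leq n$, and numbers $0=s_0\leq\dots\leq s_n<s_{n+1}=\infty$ such that
\begin{itemize}
\item $M-sE$ is nef on $T_j$ for finite $s\in[s_j,s_{j+1}]$;
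\item the pullbacks of $M-s_jE$ from $T_{j-1}$ and from $T_j$ agree.
\end{itemize}
On each $T_j$ the pair $(E,\Diff(B_j))$ is klt and numerically trivial, with big boundary. So $E$ is of del Pezzo type.

Put $G_s=K_{T_j}+\lceil M-sE\rceil$. Then $G_s=K_{T_j}+\Delta_j+\theta E+(M-sE)$, where $0\leq\theta<1$ and $0\leq\Delta_j\leq B_j$. By Theorem \ref{thm:BK}(2), $G_0$ has the same cohomology as $G$, and $G_{s_j}$ has the same cohomology on $T_{j-1}$ and on $T_j$. As $s$ increases, $G_s$ drops by $E$ at the values $s>0$ where $\theta=0$. At such a value in $(s_j,s_{j+1}]$, Proposition \ref{prop:ses} gives
\[
0\to\cO_{T_j}(G_s)\to\cO_{T_j}(G_s+E)\to\cO_E(G')\to0,
\]
where $G'\sim_\Q K_E+\Delta'+(M-sE)|_E$ and $0\leq\Delta'\leq\Diff(B_j)$. The divisor $(M-sE)|_E$ is nef and big, so $H^i(E,G')=0$ for $i>0$ by Theorem \ref{thm:ABL}.

Fix $i>0$ and let $P=H^i(T_n,G_{s_n})$. We have shown that $H^i(T,G)$ is a quotient of $P$, and that $H^i(T_n,G_{s_n}-mE)\to P$ is surjective for all $m\geq0$. Since $-E$ is nef on $T_n$, the support of $E$ is the whole closed fibre. By the theorem on formal functions, the image of the last map lies in $\fm P$ for $m\gg0$. Hence $P=0$.
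\end{proof}

\begin{corollary}\label{cor:van}
Let $(Y,S+B)$ be as in Proposition \ref{prop:ses}, of dimension four. Suppose that there is a klt pair $(S,B')$ with $B'\geq\Diff_S(B)$ and $-(K_S+B')$ nef and big. Assume that $S$ is not contained in the closed fibre, or that $p>p_0$. Let $D$ be a nef $\Q$-Cartier Weil divisor. Then $H^i(S,G_D)=0$ for $i>0$. If $-S$ is ample, then also $H^i(Y,D)=0$ for $i>0$.
\end{corollary}

\begin{proof}
The divisor $G_D-K_S-(B'-\Delta_D)\sim_\Q D|_S-(K_S+B')$ is nef and big, so Proposition \ref{prop:KV} gives the first claim. If $-S$ is ample, this claim applies to $D-mS$ for all $m\geq0$. Hence $H^i(Y,D-mS)\to H^i(Y,D)$ is surjective, and Serre vanishing finishes the proof.
\end{proof}

\section{Flips with an ample boundary component}

\begin{theorem}\label{thm:flip}
Let $R$ be a normal four-dimensional base ring, and let $Y\to\Spec R$ be a small projective birational morphism. Let $(Y,S+A+B)$ be dlt, where $S$ and $A$ are $\Q$-Cartier prime divisors and $\lfloor B\rfloor=0$. Suppose that $A$ is ample and that
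\[
S\sim_\Q-\alpha A,\qquad K_Y+S+A+B\sim_\Q-\delta A
\]
for positive rational numbers $\alpha$ and $\delta$. Then $\bigoplus_{m\geq0}H^0(Y,mS)$ is a finitely generated $R$-algebra.
\end{theorem}

Step 1 below combines the induction on the order of vanishing along $A$ from \cite{HW23} with the use of an auxiliary ample divisor, as in the extension theorem of \cite{HM}.

\begin{proof}
We may assume that $Y\neq\Spec R$. Throughout, $D$ denotes a divisor in $\Z S+\Z A$. Proposition \ref{prop:ses} and Corollary \ref{cor:van} apply to the plt pair $(Y,S+(1-\epsilon)A+B)$. Thus $S$ is normal, we have the restriction sequences, and
\begin{equation}\label{eq:nef}
H^1(Y,D)=H^1(S,G_D)=0\quad\text{if $D$ is nef.}
\end{equation}
The dlt pair has simple normal crossings at the generic points of $S\cap A$. So $W=A|_S$ is reduced, and adjunction gives a plt pair $(S,W+B_S)$ with $K_S+W+B_S\sim_\Q-\delta W$ and $\Delta_D\leq B_S$.

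We replace $R$ by the completion of its strict henselisation. The facts just listed are preserved, and they are all that we use about the singularities of $Y$. The normal scheme $S$ stays irreducible, because it contains the closed fibre. The divisor $A$ stays reduced.

\medskip
\emph{Step 0: the log canonical model of $S$.}
The morphism $S\to S_0=\Spec H^0(S,\cO_S)$ is birational. The components of the ample divisor $W$ are disjoint, so each is nef, and by the negativity lemma none is exceptional. Let $W_0\subset S_0$ be the image of $W$. The algebra
\begin{equation}\label{eq:algebra}
\bigoplus_{l\geq0}H^0(S,-lW)=\bigoplus_{l\geq0}H^0(S_0,-lW_0)
\end{equation}
is finitely generated, since $-W$ is proportional to the klt divisor $K_S+(1-\epsilon)W+B_S$. Let $S^+$ be its $\Proj$. Then $S^+\to S_0$ is small \cite[Lemma 6.2]{KM}, $-W^+$ is ample, and the transformed pair $(S^+,W^++B^+)$ is plt. The divisor $W^+$ is the whole preimage of $W_0$. It is therefore connected and, being normal, irreducible.

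Let $U\subseteq S_0$ be the largest open set over which $S\to S_0$ is an isomorphism. We regard $U$ as an open subset of both $S$ and $S^+$. The set $\Sigma=S^+\setminus U$ has dimension at most one. It is contained in $W^+$, because $W$ meets every positive-dimensional fibre of $S\to S_0$. Below, $\xi$ runs over the generic points of the one-dimensional components of $\Sigma$.

Take a log resolution $\mu\colon S'\to S$ of $(S,W+B_S)$ that dominates $S^+$. Write $K_{S'}+W'+B'=\mu^*(K_S+W+B_S)$, where $W'$ is the strict transform, and let $B''$ be the positive part of $B'$. Fix a very ample divisor $H$ on $S'$. Choose an effective divisor $C$ not containing $W'$ such that $\cO_{S'}(-C)$ is globally generated and
\begin{equation}\label{eq:C}
-C-K_{S'}-bW'-B''-4H\quad\text{is ample for all }0\leq b\leq1 .
\end{equation}
This is possible because $S'$ is birational to the affine scheme $S_0$ and $W'$ is not exceptional over it. From now on we omit pullbacks of $\Q$-Cartier divisors from the notation.

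\medskip
\emph{Step 1: let $l\geq0$ and $0\neq\sigma\in H^0(S,-lW)$. Then $\cO_{S'}(-\dv\sigma-C)$ is generated by restrictions of elements of $H^0(Y,-lA)$.}

We prove by induction on $0\leq j\leq l$ that it is generated by restrictions of elements of $H^0(Y,-jA)$. For $j=0$ this holds because $H^1(Y,-S)=0$, so that every function on $S$ lifts.

Suppose it holds for some $j<l$. Let $Y'\to Y$ be the normalised blow-up of the ideal generated by the chosen lifts, and let $\cO_{Y'}(-F)$ be its inverse image. Then $-F$ is base point free, the pushforward of $F$ to $Y$ is at least $jA$, and $F$ restricts to $\dv\sigma+C$ on $S'$. For a rational $0<\epsilon<1$ with $\epsilon j<\delta$, put
\[
M=-(1-\epsilon)F-(K_Y+S+A+B)-\epsilon jA .
\]
This divisor is big and semiample. The pushforward of $K_{Y'}+S+\lceil M\rceil$ to $Y$ is at most $-(j+1)A$. On $S'$ we have $\dv\sigma-jW\geq(l-j)W\geq W'$, and so
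\begin{align*}
M|_{S'}&=-\dv\sigma-C-K_{S'}-W'-B'+\epsilon(\dv\sigma-jW+C)\\
&\geq-\dv\sigma-C-K_{S'}-(1-\epsilon)W'-B''.
\end{align*}
By Lemma \ref{lem:lift}, every element of $\Bz(S',(1-\epsilon)W'+B'';-\dv\sigma-C)$ lifts to $H^0(Y,-(j+1)A)$. By \eqref{eq:C} and Theorem \ref{thm:B0}(2), these elements generate $\cO_{S'}(-\dv\sigma-C)$.

\medskip
\emph{Step 2: there are $l_0>0$, with $l_0W^+$ Cartier, and sections $c_\xi\in H^0(S,-l_0W)$ with the following properties. The section $c_\xi$ generates $\cO_{S^+}(-l_0W^+)$ at $\xi$, and for all $D$ and all $\sigma\in H^0(S,G_D)$ the product $c_\xi\sigma$ lifts to $H^0(Y,D-l_0A)$.}

Choose $\gamma\in H^0(S',-C)$ not vanishing along $W'$. For a small rational $\eta>0$ put $\Lambda=B^++\eta\dv\gamma$ on $S^+$, so that $(W^+,\Diff(\Lambda))$ is a klt surface. In particular $W^+$ is $\Q$-factorial. Let $\Sigma_\xi$ be the closure of $\xi$, and raise its coefficient in $\Diff(\Lambda)$ to one. Adjunction gives an effective divisor on the normalisation of $\Sigma_\xi$. For this divisor, and for large and divisible $l_0$, the line bundle $-l_0W^+$ has a nonzero $+$-stable section on the normalisation. For a projective curve this follows from Theorem \ref{thm:B0}(2) at a general point. For the spectrum of a discrete valuation ring it follows from the surjectivity of the trace. Applying Theorem \ref{thm:B0}(1) twice, we lift this section to
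\[
c_\xi\in\Bz(S^+,\Lambda;-l_0W^+)\subseteq H^0(S,-l_0W).
\]
It generates at $\xi$. We take the same $l_0$ for all $\xi$, and so large that $t=l_0-1-\delta>0$.

Let $0\neq\sigma\in H^0(S,G_D)$ and write $D\sim_\Q-\lambda A$. Suppose first that $\lambda\geq0$. Replace $D$ by a linearly equivalent divisor not containing $S$, so that $\sigma$ is a rational function with $\dv\sigma+D|_S\geq0$. For a sufficiently divisible $N\geq1/\eta$, write $ND=-N\lambda A+\dv h$, and choose global generators $\tau_i$ of $\cO_{S^+}(-NtW^+)$. The functions $\sigma^Nh|_S\tau_i$ belong to $H^0(S,-N(\lambda+t)W)$. Apply Step 1 to each of them and take the normalised blow-up $Y'\to Y$ of the ideal generated by all the lifts. We get a divisor $F$ such that $-F$ is base point free, the pushforward of $F$ is at least $N(\lambda+t)A$, and
\[
F|_{S'}=\dv(\sigma^Nh|_S)+NtW^++C .
\]
The divisor
\[
M=-\tfrac1N(F-\dv h)-(K_Y+S+(1+\delta)A+B)
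\]
is big and semiample, since the last bracket is $\Q$-linearly trivial. The pushforward of $K_{Y'}+S+\lceil M\rceil$ is at most $D-(t+1+\delta)A=D-l_0A$. The pullbacks of the $\Q$-linearly trivial divisors $K_S+(1+\delta)W+B_S$ and $K_{S^+}+(1+\delta)W^++B^+$ agree. Since $C/N\leq\eta\dv\gamma$, we get
\[
M|_{S'}=-\dv\sigma-(K_{S^+}+B^++l_0W^+)-\tfrac1NC\geq-\dv\sigma-l_0W^+-(K_{S^+}+\Lambda).
\]
Hence $c_\xi\sigma\in\Bz(S';M|_{S'})$, and it lifts by Lemma \ref{lem:lift}.

Taking $D=0$ and $\sigma=1$, we obtain a lift $\tilde c_\xi\in H^0(Y,-l_0A)$ of $c_\xi$. If $\lambda<0$, then $\sigma$ itself lifts by \eqref{eq:nef}, and so does $c_\xi\sigma$.

\medskip
Call an element of $H^1(Y,D)$ or of $H^1(S,G_D)$ \emph{torsion} if, for every $\xi$, its product with some power of $\tilde c_\xi$ is zero.

\medskip
\emph{Step 3: $H^1(S,G_D)$ has no nonzero torsion element.}

By \eqref{eq:nef} we may assume that $D\sim_\Q-\lambda A$ with $\lambda>0$. Write $G=G_D$. Since $K_S-G\sim_\Q K_S+\Delta_D+\lambda W$, Proposition \ref{prop:KV} gives $H^i(S,K_S-G)=0$ for $i>0$. The sheaf $\cO_S(G)$ is Cohen--Macaulay. By Grothendieck duality and local duality, the local cohomology of the complex $R\Gamma(S,G)$ at a point of $S_0$ of codimension $e$ is therefore concentrated in degree $e$. All points of $S_0\setminus U$ have codimension at least two, so
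\[
H^1(S,G)\to H^1(U,G)\quad\text{is injective.}
\]

Let $G^+$ and $\Delta_D^+$ be the pushforwards to $S^+$. Add a general ample divisor to $(1-\epsilon)W+B_S$ and push forward. This gives a klt pair $(S^+,B^\natural)$ with $K_{S^+}+B^\natural\sim_\Q0$ and $B^\natural\geq\Delta_D^+$. The divisor
\[
G^+-K_{S^+}-(B^\natural-\Delta_D^+)\sim_\Q G^++\Delta_D^+\sim_\Q-\lambda W^+
\]
is ample. So $H^1(S^+,G^+)=0$ by Proposition \ref{prop:KV}, and $\cO_{S^+}(G^+)$ has depth three at closed points by Theorem \ref{thm:BK}(1). These two facts give, in turn, the injections
\[
H^1(U,G)\hookrightarrow H^2_\Sigma(S^+,G^+)\hookrightarrow\bigoplus_\xi H^2_\xi(\cO_{S^+}(G^+)).
\]
On the summand indexed by $\xi$, multiplication by $c_\xi$ is injective. So a torsion element is zero.

\medskip
\emph{Step 4: conclusion.}
Consider the exact sequence
\[
H^0(Y,D)\to H^0(S,G_D)\to H^1(Y,D-S)\xrightarrow{\ \iota\ }H^1(Y,D)\to H^1(S,G_D).
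\]
By Step 2, for every $D$ the kernel of $\iota$ is killed by each $\tilde c_\xi$. Let $u\in H^1(Y,D)$ be torsion. By Step 3, $u=\iota(u')$. A power of $\tilde c_\xi$ carries $u'$ into a kernel of $\iota$, so $u'$ is torsion too. Repeating this, we find that $u$ comes from $H^1(Y,D-mS)$ for every $m$, and so $u=0$ by \eqref{eq:nef}. Thus none of the groups $H^1(Y,D)$ has torsion. In particular $\ker\iota=0$, and $H^0(Y,D)\to H^0(S,G_D)$ is surjective for every $D$.

The quotient of $\bigoplus_{m\geq0}H^0(Y,mS)$ by the degree one section defining $S$ therefore agrees, in positive degrees, with the domain $\bigoplus_{m\geq0}H^0(S,G_{mS})$. This domain shares a Veronese subalgebra with \eqref{eq:algebra}, so it is finitely generated. The theorem follows by induction on the degree.
\end{proof}

\section{Plt blow-ups}

Let $X$ be the spectrum of a four-dimensional base ring, let $(X,\Delta)$ be klt, and let $\pi\colon V\to X$ be a good log resolution which is not an isomorphism. Let $E_i$ be the exceptional prime divisors and $a_i>0$ their log discrepancies. Choose positive real numbers $h_i$, linearly independent over $\Q$, such that $-\sum h_iE_i$ is ample.

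\begin{theorem}\label{thm:plt}
There is a projective birational morphism $g\colon Y\to X$ with a single exceptional divisor $S$ such that
\begin{itemize}
\item $(Y,S+\Delta_Y)$ is plt, where $\Delta_Y$ is the strict transform of $\Delta$;
\item $-S$ and $-(K_Y+S+\Delta_Y)$ are ample;
\item $S$ is the transform of the divisor $E_i$ with the smallest $a_i/h_i$;
\item $H^j(V,\cO_V)\simeq H^j(Y,\cO_Y)$ for all $j$.
\end{itemize}
\end{theorem}

\begin{proof}
We run the MMP of \cite{Kol}. On a birational contraction $Y$ of $V$ over $X$, keep the name $E_i$ for the divisors that survive, and put
\[
\Theta=\Delta_Y+\sum E_i,\qquad D_r=\sum(a_i-rh_i)E_i .
\]
Then $K_Y+\Theta\sim_\Q D_0$. We consider models $Y$ on which the $E_i$ are $\Q$-Cartier, $(Y,\Theta)$ is dlt, and $D_{r'}$ is ample for some $r'>0$. The model $V$ is one of them. Lowering slightly the coefficients of all but one of the $E_i$ gives a plt pair, so each $E_i$ is normal by Proposition \ref{prop:ses}. Suppose that at least two of the $E_i$ survive on $Y$.

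\medskip
\emph{Step 1: the contraction.}
Decrease $r$ from $r'$ until $D_r$ is nef but not ample. By the negativity lemma, $r\geq a_i/h_i>0$ for each surviving $E_i$. The divisor $D_r$ is a convex combination of $D_0$ and $D_{r'}$, so it is proportional to the sum of $K_Y+\Theta$ and an ample divisor. Every $D_0$-negative curve lies in some $E_i$. By the cone theorem on the threefolds $E_i$, there are finitely many curves which suffice to test nefness and ampleness of all divisors near $D_r$.

Call a curve $C$ \emph{null} if $D_r\cdot C=0$. Then $D_0\cdot C=r\sum h_iE_i\cdot C$ is negative. If $C'$ is also null, then
\[
\sum_ih_i\big((D_0\cdot C')(E_i\cdot C)-(D_0\cdot C)(E_i\cdot C')\big)=0.
\]
By linear independence, the vectors $(E_i\cdot C)_i$ and $(E_i\cdot C')_i$ are positively proportional. So the null curves cut out a single rational hyperplane $\Pi$ in $\bigoplus\R E_i$. Choose $S$ among the $E_i$ that is negative on them.

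Let $N\in\Pi$ be rational and close to $D_r$. It is nef, it is trivial exactly on the null curves, and $N-\epsilon S$ is ample for small $\epsilon>0$. Hence its exceptional locus $\mathbb E(N)$ lies in $S$. By the three-dimensional base point free theorem, $N$ is semiample on $S$ and on the characteristic zero locus $Y_\Q$, which has dimension at most three. A nef line bundle on a scheme projective over an excellent base is semiample if it is so on $\mathbb E(N)$ and on $Y_\Q$ \cite[Theorem 1.2]{Wit}. Thus $N$ defines a birational contraction $f\colon Y\to Z$ of exactly the null curves, with exceptional locus inside $S$.

All such $N$ define the same $f$. So every rational divisor in $\Pi$ is the pullback of a $\Q$-Cartier divisor on $Z$, and $D_r$ is the pullback of an ample divisor $D_{r,Z}$. In particular, over $Z$ each $E_i$ is $\Q$-linearly equivalent to a multiple of $S$, and $-S$ is $f$-ample.

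At least one $E_i$ survives on $Z$. By the negativity lemma, $-D_{r,Z}$ is effective, and its support contains every exceptional divisor and the closed fibre of $Z\to X$. Suppose that $f$ is small or contracts $S$ to a closed point. Then $S$ has negative coefficient in $D_r$, and all coefficients of $D_r$ are nonpositive. Since $D_r$ is trivial on null curves, we conclude:
\begin{equation}\label{eq:A}
\text{in these two cases some divisor $A$ among the $E_i$ is $f$-ample.}
\end{equation}

\medskip
\emph{Step 2: the next model, and termination.}
If $f$ contracts $S$, the next model is $Z$. If $f$ is small, lower slightly the coefficients of the $E_i$ other than $S$ and $A$, and apply Theorem \ref{thm:flip} at the closed points of $Z$. It shows that the flip $Y^+=\Proj_Z\bigoplus_{m\geq0}\cO_Z(mS)$ exists, and this is the next model. In both cases the surviving $E_i$ are $\Q$-Cartier, the new pair is dlt by the negativity lemma, and $D_{r-\epsilon}$ is ample.

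Only finitely many steps are divisorial. A flipping curve lies in $S$ and meets $A$, so every flipping locus meets a two-dimensional log canonical centre. By the proof of special termination \cite[Theorem 4.2.1]{Fuj}, after finitely many flips the flipping loci are disjoint from all log canonical centres of dimension at most two. This part of that proof uses only adjunction and the birational geometry of excellent curves and surfaces, and it does not use $\Q$-factoriality. Hence we reach a model $Y$ with one exceptional divisor $S=E_1$.

On this model an exceptional divisor is ample, so $-S$ is ample. As $K_Y+\Theta\sim_\Q a_1S$, the first two claims hold. Put $r_1=a_1/h_1$. Every step took place at some $r\geq r_1$, so it was $D_{r_1}$-nonpositive. Since $D_{r_1}=0$ on $Y$, the divisor $D_{r_1}$ is effective on $V$. This is the third claim.

\medskip
\emph{Step 3: cohomology.}
It remains to prove that $Rf_*\cO_Y=\cO_Z$ at each step, and likewise for $f^+\colon Y^+\to Z$. We localise at a closed point $z$ in the image of the exceptional locus. When a result on plt pairs is applied to one of the $E_i$, the coefficients of the others are first lowered slightly.

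If $S$ is not contracted to $z$, then $Rf_*\cO_Y=\cO_Z$ by Corollary \ref{cor:van}.

Suppose that $f(S)=z$, and take $A$ as in \eqref{eq:A}. The divisor $A$ is not contained in the closed fibre. Apply the first part of Corollary \ref{cor:van} with $A$ in the role of $S$ and $D=mA$. For $j\geq2$ and $m\geq1$ it shows that $H^j(Y,(m-1)A)\to H^j(Y,mA)$ is injective. Hence $H^j(Y,\cO_Y)=0$ for $j\geq2$, by Serre vanishing. For $j=1$, note that $H^0(S,G_{mS})=0$ for $m\geq1$, because $-S|_S$ is ample. Therefore
\[
H^1_S(Y,\cO_Y)=\varinjlim H^0(Y,\cO_Y(mS)/\cO_Y)=0,
\]
and $H^1(Y,\cO_Y)$ embeds in $H^1(Y\setminus S,\cO_Y)=H^2_z(\cO_Z)$. The last group vanishes by Proposition \ref{prop:ses}, applied on $Z$ along $f(A)\ni z$.

Finally consider $f^+$, for which $-A^+$ is ample. Add a general ample divisor to the different on $A$, to get a klt pair whose log canonical divisor is $\Q$-linearly trivial. Let $(A^+,B')$ be its crepant transform. On a common model of $Y$ and $Y^+$, the pullback of the log canonical divisor of $Y$ exceeds that of $Y^+$ by an effective exceptional divisor. Restricting to the transform of $A$, we see that $B'$ dominates the different on $A^+$. Since $A^+$ is birational onto its image in $Z$, the trivial divisor $-(K_{A^+}+B')$ is nef and big. Corollary \ref{cor:van} now gives $Rf^+_*\cO_{Y^+}=\cO_Z$.
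\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $p_0$ from Theorem \ref{thm:jiang} and localise at a closed point $x$. If the local ring has dimension at most three, the result is \cite[Theorems 3 and 19]{BK}. If $\pi$ is an isomorphism, there is nothing to prove. Otherwise let $g\colon Y\to X$ and $S$ be as in Theorem \ref{thm:plt}. The rest of the proof uses only that $p>p_0$ or $g(S)\neq\{x\}$.

Let $D$ be a $\Q$-Cartier Weil divisor on $X$, and put $D_Y=\lfloor g^*D\rfloor=g^*D-\theta S$ with $0\leq\theta<1$. This divisor is nef, so Corollary \ref{cor:van} gives
\begin{equation}\label{eq:push}
Rg_*\cO_Y(D_Y)=\cO_X(D).
\end{equation}
For $D=0$, together with Theorem \ref{thm:plt}, this gives $R\pi_*\cO_V=\cO_X$.

Let $\Phi$ be the closed fibre of $g$. It is contained in $S$, so the sheaves $\cO_Y(D_Y+mS)$ are Cohen--Macaulay by Proposition \ref{prop:ses}. For $m\geq1$ consider
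\[
0\to\cO_Y(D_Y+(m-1)S)\to\cO_Y(D_Y+mS)\to\cO_S(G_m)\to0 .
\]
We have $K_S-G_m\sim_\Q K_S+\Delta_m-(m-\theta)S|_S$, where $0\leq\Delta_m\leq\Diff_S(\Delta_Y)$ and $-(m-\theta)S|_S$ is ample. Proposition \ref{prop:KV} gives $H^i(S,K_S-G_m)=0$ for $i>0$. By duality, $H^j_\Phi(S,G_m)=0$ for $j<3$. So
\[
H^i_\Phi(Y,D_Y)\to H^i_\Phi(Y,D_Y+mS)
\]
is injective for $i<4$. For large and divisible $m$ the target vanishes, by duality and Serre vanishing. Using \eqref{eq:push} we get
\[
H^i_x(\cO_X(D))=H^i_\Phi(Y,D_Y)=0\qquad\text{for }i<4 .
\]
Thus $\cO_X(D)$ is Cohen--Macaulay, and in particular so is $X$. Grothendieck duality turns $R\pi_*\cO_V=\cO_X$ into $R\pi_*\omega_V=\omega_X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
After blowing up a stratum of the resolution, we may assume that some exceptional divisor $E_i$ is a log canonical place of $(X,\Delta+\Gamma)$. The resolution remains good, and $R\pi_*\cO_V$ does not change. Fix the $h_i$, and replace $\Delta$ by the klt boundary $\Delta+(1-\eta)\Gamma$. As $\eta\to0$, the log discrepancy $a_i$ tends to zero exactly when $E_i$ is a log canonical place. So for small $\eta>0$ the divisor $S$ of Theorem \ref{thm:plt} is such a place. By assumption $g(S)$ is not the closed point, and the preceding proof applies.
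\end{proof}

\section{Applications and open problems}

The first application concerns degenerations of threefolds, for instance over the $p$-adic integers.

\begin{corollary}
Let $\mathcal X$ be flat and proper, of relative dimension three, over an excellent discrete valuation ring with perfect residue field of characteristic $p>p_0$. Suppose that $(\mathcal X,\Delta)$ is klt and has a good log resolution $V$. Then the special fibre of $\mathcal X$ is Cohen--Macaulay, and $H^i(\mathcal X,\cO_{\mathcal X})\simeq H^i(V,\cO_V)$ for all $i$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main}. The special fibre is a Cartier divisor on the Cohen--Macaulay scheme $\mathcal X$.
\end{proof}

The second extends \cite[Corollary 5.1]{HW19} to fourfolds.

\begin{corollary}
Let $f\colon X\to Z$ be a projective birational morphism between fourfolds over an algebraically closed field $k$ of characteristic $p>p_0$. Suppose that $(X,\Delta_X)$ and $(Z,\Delta_Z)$ are klt and have a common good log resolution. If $X$ lifts to $W_m(k)$, then so does $f$.
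\end{corollary}

\begin{proof}
Theorem \ref{thm:main} gives $Rf_*\cO_X=\cO_Z$. A morphism with this property lifts whenever its source does \cite[Proposition 2.1]{LS}.
\end{proof}

\begin{remark}\label{rem:sharp}
Theorem \ref{thm:five} is false for $p=2,3,5$. Take a klt threefold singularity $t\in T$ that is not Cohen--Macaulay (\cite{CT}, \cite{Ber}, \cite{ABL}), and a boundary on $T$ which is log canonical with $t$ as a log canonical centre. On $T\times\mathbb A^1$ the pullback of this boundary has a one-dimensional log canonical centre and no zero-dimensional one. A good log resolution is obtained from one of $T$. However, $T\times\mathbb A^1$ is not Cohen--Macaulay along $\{t\}\times\mathbb A^1$.
\end{remark}

In the proof of Theorem \ref{thm:main}, the bound $p>p_0$ is needed only for the last exceptional divisor, and only when it lies over the closed point. We do not know the optimal value of $p_0$. For imperfect residue fields, one would need Theorem \ref{thm:jiang} over such fields.

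\begin{question}
Does Theorem \ref{thm:main} hold for imperfect residue fields? Does it hold in every dimension $n$, with a constant $p_0$ depending only on $n$?
\end{question}

\begin{thebibliography}{HW23}

\bibitem[ABL]{ABL} E.~Arvidsson, F.~Bernasconi, J.~Lacini, \emph{On the Kawamata--Viehweg vanishing theorem for log del Pezzo surfaces in positive characteristic}, Compos. Math. \textbf{158} (2022).

\bibitem[Ber]{Ber} F.~Bernasconi, \emph{Kawamata--Viehweg vanishing fails for log del Pezzo surfaces in characteristic 3}, J. Pure Appl. Algebra \textbf{225} (2021).

\bibitem[BK]{BK} F.~Bernasconi, J.~Koll\'ar, \emph{Vanishing theorems for threefolds in characteristic $p>5$}, Int. Math. Res. Not. (2023). Numbering as in arXiv:2012.08343.

\bibitem[Bha]{Bha} B.~Bhatt, \emph{Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem[BMP]{BMP} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, J.~Witaszek, \emph{Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{138} (2023).

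\bibitem[Bhu]{Bhu} S.~Bhutani, \emph{On Kawamata--Viehweg vanishing for surfaces of del Pezzo type over imperfect fields}, arXiv:2509.18397.

\bibitem[BW]{BW} C.~Birkar, J.~Waldron, \emph{Existence of Mori fibre spaces for 3-folds in char $p$}, Adv. Math. \textbf{313} (2017).

\bibitem[CT]{CT} P.~Cascini, H.~Tanaka, \emph{Purely log terminal threefolds with non-normal centres in characteristic two}, Amer. J. Math. \textbf{141} (2019).

\bibitem[Fuj]{Fuj} O.~Fujino, \emph{Special termination and reduction to pl flips}, in: Flips for 3-folds and 4-folds, Oxford University Press, 2007.

\bibitem[GNT]{GNT} Y.~Gongyo, Y.~Nakamura, H.~Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. \textbf{21} (2019).

\bibitem[HM]{HM} C.~Hacon, J.~McKernan, \emph{Existence of minimal models for varieties of log general type II}, J. Amer. Math. Soc. \textbf{23} (2010).

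\bibitem[HW19]{HW19} C.~Hacon, J.~Witaszek, \emph{On the rationality of Kawamata log terminal singularities in positive characteristic}, Algebr. Geom. \textbf{6} (2019); arXiv:1706.03204.

\bibitem[HW23]{HW23} C.~Hacon, J.~Witaszek, \emph{On the relative minimal model program for fourfolds in positive and mixed characteristic}, Forum Math. Pi \textbf{11} (2023); arXiv:2009.02631.

\bibitem[Jia]{Jia} X.~Jiang, \emph{Boundedness and Kawamata--Viehweg vanishing for threefolds of Fano type in large characteristic}, arXiv:2611.32354.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Relative MMP without $\Q$-factoriality}, Electron. Res. Arch. \textbf{29} (2021).

\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[KW]{KW} J.~Koll\'ar, J.~Witaszek, \emph{Resolution and alteration with ample exceptional divisor}, arXiv:2102.03162.

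\bibitem[LS]{LS} C.~Liedtke, M.~Satriano, \emph{On the birational nature of lifting}, Adv. Math. \textbf{254} (2014).

\bibitem[Rep]{Rep} \emph{Resolution of singularities in large characteristic}, in: Report on the first Jane Street Math+AI Workshop, arXiv:2612.50916.

\bibitem[Tot]{Tot} B.~Totaro, \emph{The failure of Kodaira vanishing for Fano varieties, and terminal singularities that are not Cohen--Macaulay}, J. Algebraic Geom. \textbf{28} (2019).

\bibitem[Wit]{Wit} J.~Witaszek, \emph{Keel's base point free theorem and quotients in mixed characteristic}, Ann. of Math. (2) \textbf{195} (2022).

\end{thebibliography}

\end{document}
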